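\documentclass{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\bits}[1]{\{0,1\}^{#1}}
\newcommand{\norm}[2][]{\left\lVert #2\right\rVert_{#1}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bDel}{\mathbf{\Delta}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Samp}{\mathsf{Samp}}
\newcommand{\Ext}{\mathsf{E}}
\newcommand{\vst}{v_{\mathsf{st}}}
\newcommand{\ved}{v_{\mathsf{ed}}}
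\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Real}{Re}

\title{Beating Nisan's Seed Length for\\ Polynomial-Width Permutation Branching Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For permutation read-once branching programs (ROBPs) of length $n$ and polynomial width with an arbitrary set of accept states, the best known pseudorandom generators (PRGs) have the seed length $O(\log^2 n)$ of Nisan's generator, even for constant error. Hoza, Pyne and Vadhan (Algorithmica 2024) proved that no spectral analysis of the INW generator can do better.

In this work, we obtain a shorter seed by replacing spectral approximation with a notion of approximation in the $\ell_q$ operator norm, for large $q$. For every constant $c>0$ and error $\eps\ge 2^{-\log^{1-c}n}$, we prove the following.
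\begin{itemize}
\item There is an explicit PRG for polynomial-width permutation ROBPs with seed length
$$O\left(\log^2 n/\log\log n\right).$$
The same bound holds if up to $2^{\log^{1-c}n}$ layers of the program are arbitrary.
\item There is an explicit weighted PRG for polynomial-width permutation ROBPs with seed length
$$O\left(\log^{3/2} n/\sqrt{\log\log n}\right),$$
improving on the previous bound of $O(\log^{3/2}n)$. It is obtained by extending the recursive error reduction of Chattopadhyay and Liao (ITCS 2024) to arbitrary operator norms.
\end{itemize}

For permutation ROBPs, our bounds depend only on the number $a$ of accept states and not on the width. In this generality the PRG is optimal. For error $1/16$ and $(\log\log n)^2\le\log a\le n^{1/3}$, we show that the best possible seed length is $\Theta(\log n\cdot\log a/\log\log a)$.
\end{abstract}

\section{Introduction}
How short a random seed suffices to fool every computation that has little memory and reads its random bits once? The standard model for such a computation is the read-once branching program.

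\begin{definition}[ROBPs]
An ROBP $B$ of length $n$ and width $w$ over an alphabet $\Sigma$ consists of a start state $v_0\in[w]$, a set $V_{\mathrm{acc}}\subseteq[w]$ of accept states, and layers $B_1,\dots,B_n:[w]\times\Sigma\to[w]$. On input $x\in\Sigma^n$ it visits the states $v_i=B_i(v_{i-1},x_i)$, and $B(x)\in\{0,1\}$ indicates whether $v_n\in V_{\mathrm{acc}}$. The alphabet is $\{0,1\}$ unless we say otherwise.
\end{definition}

\begin{definition}[PRGs and WPRGs]
A pair $G:\bits{d}\to\Sigma^n$, $\rho:\bits{d}\to\mathbb{R}$ is an \emph{$\eps$-weighted PRG} ($\eps$-WPRG) for a class of ROBPs if every $B$ in the class satisfies
$$\left|\E_{s}[\rho(s)B(G(s))]-\E_{x}[B(x)]\right|\le\eps,$$
where $s$ and $x$ are uniform. If $\rho\equiv1$, then $G$ is an \emph{$\eps$-PRG}. The \emph{seed length} is $d$, and the generator is \emph{explicit} if it is computable in space $O(d)$.
\end{definition}

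A random function is a PRG with seed length $O(\log(nw/\eps))$. The explicit generators of Nisan~\cite{Nis92} and of Impagliazzo, Nisan and Wigderson (INW)~\cite{INW94} use $O(\log n\cdot\log(nw/\eps))$ bits. For $w=\poly(n)$ this is $O(\log^2n)$, and it has not been improved. A recent preprint~\cite{Ope26} announces $\mathbf{L}=\mathbf{BPL}$, but it does not proceed by constructing a PRG (see the discussion in~\cite{CDG26}).

\subsection{Permutation branching programs}
Much of what is known beyond Nisan's bound concerns reversible computation.

\begin{definition}[Permutation ROBPs]
A layer $B_i$ is a \emph{permutation layer} if $B_i(\cdot,\sigma)$ is a bijection for every $\sigma\in\Sigma$. A \emph{permutation ROBP} is an ROBP all of whose layers are permutation layers.
\end{definition}

These programs capture products in finite groups and walks on consistently labeled graphs. They form a subclass of the \emph{regular} ROBPs, in which every state has $|\Sigma|$ incoming edges. For constant width and constant error, the INW generator fools permutation ROBPs with seed length $O(\log n)$~\cite{KNP11,De11,Ste12}. For larger width, Braverman, Rao, Raz and Yehudayoff~\cite{BRRY14} obtained $O(\log n\cdot\log(w\log(n)/\eps))$, even for regular ROBPs. Very recently, Cohen, Doron and Goldgraber~\cite{CDG26} reduced this to $O(\log n\cdot\log(w/\eps))$ for permutation ROBPs. Building on derandomized squaring~\cite{RV05,AKMPSV20}, Hoza, Pyne and Vadhan~\cite{HPV21} removed the dependence on $w$ when there is one accept state. With $a$ accept states, their seed length is $O(\log n\cdot\log(a\log(n)/\eps))$.

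For polynomial width and an arbitrary accept set, all of these bounds are at least of order $\log^2n$, even when $\eps$ is constant. There is a known reason. Any analysis of the INW generator that uses only the spectral gap of its expanders needs seed length $\Omega(\log n\cdot\log(w/\eps))$ for permutation ROBPs~\cite{HPV24}.

\subsection{Short programs and weighted PRGs}
Two other lines of work are relevant. Nisan and Zuckerman~\cite{NZ96} and Armoni~\cite{Arm98} used extractors to beat Nisan's generator when the program is much shorter than it is wide. Armoni's seed length is
$$O\left(\frac{\log n\cdot\log(nw/\eps)}{\max\{1,\log\log w-\log\log(n/\eps)\}}\right).$$
The saving disappears when $w=\poly(n)$, because the analysis pays for an error at each of the $n$ layers.

Weighted PRGs were introduced by Braverman, Cohen and Garg~\cite{BCG20}. Pyne and Vadhan~\cite{PV21} used them to reach seed length $\tilde O(\log^{3/2}n)$ for polynomial-width permutation ROBPs. Chen, Hoza, Lyu, Tal and Wu~\cite{CHLTW23} developed an error reduction for regular and permutation ROBPs, and Chattopadhyay and Liao~\cite{CL24} gave an inductive analysis of it through the binary recursion of~\cite{CL20}. The best current bound for permutation ROBPs with $a$ accept states is due to Cheng and Wu~\cite{CW26}. It is
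$$O\left(\log n\cdot\left(\log\log n+\sqrt{\log(a/\eps)}\right)+\log(a/\eps)\right),$$
which is $O(\log^{3/2}n)$ for polynomial width.

\subsection{Our contribution}
Our main result is that, for permutation ROBPs, a generator of the Nisan--Zuckerman type does not have to pay for an error at each layer.

\begin{theorem}\label{thm:PRG}
Let $n\ge2$, $a\ge1$ and $\eps\in(0,1)$, and put $\nu=\log(2\log(n)/\eps)$. There is an explicit $\eps$-PRG for permutation ROBPs of length $n$, of any width, with at most $a$ accept states, whose seed length is
$$O\left((\log a+\nu)\cdot\left(1+\frac{\log n}{\log(2+\log(a)/\nu)}\right)\right).$$
\end{theorem}

\begin{corollary}\label{cor:poly}
Fix $c\in(0,1)$. For $w\le\poly(n)$ and $\eps\ge2^{-\log^{1-c}n}$, there is an explicit $\eps$-PRG for permutation ROBPs of length $n$ and width $w$ with seed length $O(\log^2n/\log\log n)$.
\end{corollary}

To our knowledge, this is the first explicit PRG with seed length $o(\log^2n)$ for this class, for any nontrivial error. Since the accept set is arbitrary, the whole distribution of the final state is preserved up to total variation distance $\eps$.

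The generator also tolerates irreversible steps. The next theorem is Armoni's bound with the number of irreversible layers in the role of $n$ in the error term. For $m=n$ it recovers his bound.

\begin{theorem}\label{thm:irreversible}
There is an explicit $\eps$-PRG for ROBPs of length $n$ and width $w$ in which at most $m$ layers are not permutation layers. Its seed length is that of Theorem~\ref{thm:PRG} with $a=w$ and with $\eps/(m+1)$ in place of $\eps$. In particular, Corollary~\ref{cor:poly} remains true for $m\le2^{\log^{1-c}n}$.
\end{theorem}

The logarithm in the denominator of Theorem~\ref{thm:PRG} is the right answer for programs of unbounded width. We show this by extending the lower bound of~\cite{HPV21} from one accept state to many.

\begin{theorem}\label{thm:lower}
Let $\eps\le1/16$ and $n\ge100\log^2(a/\eps)$. Every $\eps$-PRG for permutation ROBPs of length $n$, of any width, with at most $a$ accept states has seed length
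$$\Omega\left(\frac{\log(a/\eps)\cdot\log n}{\log(2+\log(a)/\log(1/\eps))}\right).$$
\end{theorem}

Within this range, Theorems~\ref{thm:PRG} and~\ref{thm:lower} agree up to a constant factor whenever $\eps\le1/\log n$. They also agree for constant $\eps$ when $\log a\ge(\log\log n)^2$, where both give $\log n\cdot\log a/\log\log a$.

Finally, we extend the error reduction of~\cite{CL24} from the spectral norm to every operator norm. Applying it to our PRG improves the bound of~\cite{CW26} by a factor of $\sqrt{\log\log a}$.

\begin{theorem}\label{thm:WPRG}
Fix $c\in(0,1)$. Let $n,a\ge4$ satisfy $\log a\ge(\log\log n)^3$, and let $2^{-\log^{1-c}a}\le\eps<1$. There is an explicit $\eps$-WPRG for permutation ROBPs of length $n$, of any width, with at most $a$ accept states, whose seed length is
$$O\left(\log n\cdot\sqrt{\frac{\log a}{\log\log a}}+\log a\right).$$
\end{theorem}

\begin{remark}
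We obtain no improvement for error $1/\poly(n)$, or for all regular ROBPs of polynomial width. The latter would give an improvement for general ROBPs~\cite{RTV06,LPV23}. The distinguishers in Theorem~\ref{thm:lower} are very wide, so that theorem does not rule out better generators for polynomial width.
\end{remark}

\subsection{Organization}
Section~\ref{sec:setup} defines our notion of approximation and outlines the proofs. Section~\ref{sec:PRG} proves Theorems~\ref{thm:PRG} and~\ref{thm:irreversible}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}, and Section~\ref{sec:WPRG} proves Theorem~\ref{thm:WPRG}.

\section{General Setup and Proof Overview}\label{sec:setup}
\paragraph{Notation.} Logarithms are base $2$, and expectations are over uniform distributions. For $y\in\C^w$, $\norm[q]{y}$ is the usual $\ell_q$ norm. For a matrix $\bM$, $\norm[q]{\bM}$ is the induced operator norm on $\C^w$. A matrix of operator norm at most $1$ is a \emph{contraction}. Products and averages of contractions are contractions. For a complex function $f$ on a finite set, $\norm[L_q]{f}=(\E|f|^q)^{1/q}$. We write $x\circ y$ for concatenation and $x_{[\le i]}$ for the first $i$ symbols of $x$.

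\subsection{ROBPs and matrices}
We follow the matrix notation of~\cite{CL24}. Let $\bM_i(\sigma)$ be the $0/1$ matrix whose $(u,v)$ entry is $1$ exactly when $B_i(u,\sigma)=v$. For $0\le\ell<r\le n$, put
$$\bM_{\ell..r}(x)=\bM_{\ell+1}(x_1)\cdots\bM_r(x_{r-\ell}),\qquad \bM_{\ell..r}=\E_x[\bM_{\ell..r}(x)].$$
In a permutation ROBP each $\bM_{\ell..r}(x)$ is a permutation matrix, and hence a contraction in every $\ell_q$.

Let $\vst$ and $\ved$ be the indicator vectors of $v_0$ and $V_{\mathrm{acc}}$, so that $B(x)=\vst^\top\bM_{0..n}(x)\ved$. If there are at most $a$ accept states, then every matrix $\bDel$ satisfies
\begin{equation}\label{eq:accept}
|\vst^\top\bDel\ved|\le\norm[q]{\bDel\ved}\le a^{1/q}\norm[q]{\bDel}.
\end{equation}

\subsection{Disc approximation}
Fix any norm on $\C^w$, and let $\norm{\cdot}$ be the induced operator norm. We regard an error as small if it can be greatly magnified, with any complex phase, without leaving the set of contractions.

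\begin{definition}
Let $\bW$ be a contraction and $\gamma>0$. A matrix $\bDel$ is \emph{$\gamma$-small at $\bW$} if
$$\norm{\bW+\theta\bDel}\le1\qquad\text{for all }\theta\in\C\text{ with }|\theta|\le1/\gamma.$$
We call $\widetilde\bW$ a \emph{$\gamma$-disc approximation} of $\bW$ if $\widetilde\bW-\bW$ is $\gamma$-small at $\bW$.
\end{definition}

This notion is modeled on unit-circle approximation~\cite{AKMPSV20} and singular value approximation~\cite{APPSV23}, which are specific to $\ell_2$. Part 3 below is the analogue of the product theorem of~\cite{APPSV23}. Note that it does not depend on the number of factors.

\begin{lemma}\label{lemma:disc}
The following hold in every operator norm.
\begin{enumerate}
\item If $\bDel$ is $\gamma$-small at $\bW$, then $\norm{\bDel}\le\gamma$.
\item If $\bDel_1$ is $\gamma_1$-small and $\bDel_2$ is $\gamma_2$-small at $\bW$, then $\bDel_1\pm\bDel_2$ is $(\gamma_1+\gamma_2)$-small at $\bW$.
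\item If $\gamma\le1/2$ and $\widetilde\bW_i$ is a $\gamma$-disc approximation of $\bW_i$ for all $i\in[N]$, then $\widetilde\bW_1\cdots\widetilde\bW_N$ is a $4\gamma$-disc approximation of $\bW_1\cdots\bW_N$.
\item If $N\gamma\le1$ and $\bW_i$ is a $\gamma$-disc approximation of $\bW_{i-1}$ for all $i\in[N]$, then $\bW_N$ is a $2N\gamma$-disc approximation of $\bW_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For part 1, $2\bDel/\gamma$ is the difference of the contractions $\bW+\bDel/\gamma$ and $\bW-\bDel/\gamma$. For part 2, put $p_i=\gamma_i/(\gamma_1+\gamma_2)$ and write
$$\bW+\theta(\bDel_1\pm\bDel_2)=p_1\left(\bW+\tfrac{\theta}{p_1}\bDel_1\right)+p_2\left(\bW\pm\tfrac{\theta}{p_2}\bDel_2\right).$$

For part 3, consider the matrix polynomial $\bF(z)=\prod_i(\bW_i+z(\widetilde\bW_i-\bW_i))=\sum_j\bF_jz^j$. It is a contraction whenever $|z|\le1/\gamma$. Given $|\theta|\le1/(4\gamma)$, define on the unit circle
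$$K(\zeta)=1+2\Real\Big(\theta\sum_{j\ge1}\gamma^j\bar\zeta^j\Big).$$
This function has mean $1$, and it is nonnegative because $2|\theta|\gamma/(1-\gamma)\le1$. Hence
$$\E_\zeta[K(\zeta)\bF(\zeta/\gamma)]=\bF_0+\theta\sum_{j\ge1}\bF_j=\bF(0)+\theta(\bF(1)-\bF(0))$$
is an average of contractions, as required.

For part 4, suppose that $\bW_{i-1}-\bW_0$ is $s$-small at $\bW_0$. Then $\bC=\bW_0-(\bW_{i-1}-\bW_0)/s$ is a contraction. With $\bDel=\bW_i-\bW_{i-1}$ we have
$$\bW_0+\theta\bDel=\frac{s}{1+s}\bC+\frac1{1+s}\big(\bW_{i-1}+(1+s)\theta\bDel\big),$$
so $\bDel$ is $(1+s)\gamma$-small at $\bW_0$. By part 2, $\bW_i-\bW_0$ is $((1+s)(1+\gamma)-1)$-small at $\bW_0$. Induction from $s=\gamma$ gives the bound $(1+\gamma)^N-1\le2N\gamma$.
\end{proof}

\subsection{Proof overview}
Our generator has the recursive shape of the generators in~\cite{NZ96,Arm98}. A seed for a block consists of one long string $x$ and $q$ independent short labels $u_1,\dots,u_q$. The $j$-th of its $q$ sub-blocks receives the seed $\Ext(x,u_j)$, where $\Ext$ is a sampler. The recursion has depth $\log n/\log q$. We want each level to cost $O(\log a)$ bits, so a label may have only $O(\log(a)/q)$ bits. The accuracy of the sampler is then only $a^{-O(1/q)}$.

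The two usual norms cannot make use of such a sampler. In $\ell_\infty$, the errors of different blocks add up, so the accuracy must be $1/\poly(n)$. In $\ell_2$ they do not add up, but (\ref{eq:accept}) loses a factor of $\sqrt a$. In $\ell_q$ the loss is $a^{1/q}$, which is what the short labels can pay for. It remains to show that errors do not add up in $\ell_q$.

We do this in three steps. First, we construct a sampler whose error is small in the $q$-th moment, for all functions, bounded or not. Second, we show that the error of such a sampler can be magnified by a large complex factor without increasing any $L_q$ norm. Third, we deduce that using the sampler in one more sub-block gives a disc approximation. By Lemma~\ref{lemma:disc}, this change can be made in all blocks of a level at once. The whole hybrid argument then has about $q\log n/\log q$ steps, rather than $n$.

For the WPRG, we view the successive approximations of~\cite{CL20,CL24} as partial sums of a matrix polynomial. We show that this polynomial is a contraction on a large disc, so its coefficients decay quickly.

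\subsection{Expanders and samplers}
We use two standard objects. The first is a power of the lazy Gabber--Galil graph~\cite{GG81}, whose edges are given by affine bijections. When $s$ is odd, the extra bit is XORed with a bit of the label.

\begin{lemma}\label{lemma:expander}
For all $s\ge1$ and $\mu\in(0,1/2]$, there is a map $\Gamma:\bits{s}\times\bits{m}\to\bits{s}$ with $m=O(\log(1/\mu))$, computable in space $O(s+m)$, with the following properties. Each $\Gamma(\cdot,c)$ is a bijection, and $Af(y)=\E_c[f(\Gamma(y,c))]$ satisfies $\norm[L_2]{Af-\E f}\le\mu\norm[L_2]{f}$ for every $f:\bits{s}\to\C$.
\end{lemma}

\begin{lemma}[\cite{RVW00,GUV09}; see~\cite{CL20} for this form]\label{lemma:sampler}
For all $m\ge1$ and $\alpha,\delta\in(0,1/4]$, there is a map $\Samp:\bits{m'}\times\bits{d}\to\bits{m}$ with $m'=m+O(\log(1/\delta)+\log(1/\alpha))$ and $d=O(\log(1/\alpha)+\log\log(1/\delta))$ such that every $g:\bits{m}\to[0,1]$ satisfies
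$$\Pr_z\left[\left|\E_u[g(\Samp(z,u))]-\E g\right|>\alpha\right]\le\delta.$$
It is computable in space $O(m+\log(1/\delta)+\log(1/\alpha))$.
\end{lemma}

\section{PRG for Permutation ROBPs}\label{sec:PRG}
Throughout this section $q\ge2$ is an integer, and disc approximation refers to $\ell_q$.

\begin{definition}
Given $\Ext:\mathcal X\times\mathcal U\to\Sigma$ and $f:\Sigma\to\C$, write $Sf(x)=\E_u[f(\Ext(x,u))]$. We call $\Ext$ a \emph{$(q,\lambda)$-moment sampler} if $\Ext(x,u)$ is uniform for uniform $(x,u)$, and every $f:\Sigma\to\C$ satisfies
$$\norm[L_q]{Sf-\E f}\le\lambda\norm[L_q]{f}.$$
\end{definition}

Samplers for other classes of unbounded functions are studied in~\cite{Agr19}. Our construction takes one step on an expander and samples the edge label, as in the high-entropy extractors of~\cite{RVW00}.

\begin{lemma}\label{lemma:moment}
For all $s\ge1$ and $\lambda\in(0,1/2]$, there is a $(q,\lambda)$-moment sampler
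$$\Ext:\bits{s+O(q\log(1/\lambda))}\times\bits{O(\log(q/\lambda))}\to\bits{s},$$
computable in space $O(s+q\log(1/\lambda))$.
\end{lemma}
\begin{proof}
Take $\Gamma$ and $A$ from Lemma~\ref{lemma:expander} with $\mu=(\lambda/4)^{q/2}$. The operator $f\mapsto Af-\E f$ has norm at most $\mu$ on $L_2$ and at most $2$ on $L_\infty$. By the Riesz--Thorin theorem,
\begin{equation}\label{eq:expander}
\norm[L_q]{Af-\E f}\le2\mu^{2/q}\norm[L_q]{f}=\tfrac\lambda2\norm[L_q]{f}.
\end{equation}
The labels of $\Gamma$ have $m=O(q\log(1/\lambda))$ bits, so $\kappa:=2^{m/q}\le\lambda^{-O(1)}$. Take $\Samp$ from Lemma~\ref{lemma:sampler} with output length $m$, $\alpha=\lambda/(12\kappa)$ and $\delta=\alpha^q/2$. Define
$$\Ext((y,z),u)=\Gamma(y,\Samp(z,u)).$$
The lengths and the space bound are as claimed. The output is uniform because each $\Gamma(\cdot,c)$ is a bijection.

Consider any $g:\bits{m}\to\C$ with $\max|g|\le1$, and apply Lemma~\ref{lemma:sampler} to its rescaled real and imaginary parts. The sampling error $|\E_u[g(\Samp(z,u))]-\E g|$ is at most $4\alpha$ except with probability $2\delta$, and it is always at most $2$. As a function of $z$, it therefore has $L_q$ norm at most $4\alpha+2(2\delta)^{1/q}=\lambda/(2\kappa)$.

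Now fix $f$ and $y$, and let $f_y(c)=f(\Gamma(y,c))$. The domain of $f_y$ has $2^m$ points, so $\max|f_y|\le\kappa\norm[L_q]{f_y}$. Scaling the previous bound gives
$$\E_z|Sf(y,z)-Af(y)|^q\le(\lambda/2)^q\E_c|f(\Gamma(y,c))|^q.$$
Averaging over $y$ yields $\norm[L_q]{Sf-Af}\le\frac\lambda2\norm[L_q]{f}$. Together with (\ref{eq:expander}), this proves the lemma.
\end{proof}

Next we show that the error of a moment sampler can be magnified. We need an elementary inequality, proved in Appendix~\ref{app:phi}.

\begin{lemma}\label{lemma:phi}
For $z\in\C$, let $\phi(z)=|1+z|^q-1-q\Real z$. Then
$$\tfrac12|z|^2+(|z|/2)^q\le\phi(z)\le2q^2|z|^2+(2q|z|)^q.$$
\end{lemma}

\begin{lemma}\label{lemma:magnify}
Let $\Ext$ be a $(q,\lambda)$-moment sampler with $\lambda\le1/2$, and let $|\theta|\le1/(3q\sqrt\lambda)$. Then every $f:\Sigma\to\C$ satisfies
$$\norm[L_q]{\E f+\theta(Sf-\E f)}\le\norm[L_q]{f}.$$
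\end{lemma}
\begin{proof}
Let $Tf=Sf-\E f$. This operator vanishes on constants. Since the output of $\Ext$ is uniform, $Tf$ has mean zero and $T$ has norm at most $2$ on $L_1$. It has norm at most $\lambda$ on $L_q$. By the Riesz--Thorin theorem with exponent $\vartheta=q/(2q-2)\ge1/2$, its norm on $L_2$ is at most $2(\lambda/2)^\vartheta\le\sqrt{2\lambda}$.

If $\E f=0$, the claim follows from $|\theta|\lambda\le1$. Otherwise, scale $f$ so that $f=1+h$ with $\E h=0$, and put $g=\theta Th$. Both $g$ and $h$ have mean zero, so
$$\norm[L_q]{1+g}^q=1+\E\phi(g),\qquad\norm[L_q]{f}^q=1+\E\phi(h).$$
By Lemma~\ref{lemma:phi} and the two norm bounds on $T$,
\begin{align*}
\E\phi(g)&\le4q^2|\theta|^2\lambda\cdot\E|h|^2+(2q|\theta|\lambda)^q\cdot\E|h|^q\\
&\le\tfrac49\E|h|^2+\left(\tfrac23\sqrt\lambda\right)^q\E|h|^q\\
&\le\tfrac12\E|h|^2+2^{-q}\E|h|^q\ \le\ \E\phi(h).\qedhere
\end{align*}
\end{proof}

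We can now analyze one level of the recursion.

\begin{lemma}[main]\label{lemma:main}
Let $\Ext:\mathcal X\times\mathcal U\to\Sigma$ be a $(q,\lambda)$-moment sampler with $\lambda\le1/2$. For $j\in[q]$ and $\sigma\in\Sigma$, let $\bA_j(\sigma)$ be a $w\times w$ contraction in $\ell_q$. Define
$$\bA_j=\E_\sigma[\bA_j(\sigma)],\qquad\overline\bA_j(x)=\E_u[\bA_j(\Ext(x,u))],$$
and for $0\le j\le q$ define
\begin{equation}\label{eq:hybrid}
\bH_j=\E_x\left[\overline\bA_1(x)\cdots\overline\bA_j(x)\right]\bA_{j+1}\cdots\bA_q.
\end{equation}
Then for every $j\in[q]$, $\bH_j$ is a $3q\sqrt\lambda$-disc approximation of $\bH_{j-1}$.
\end{lemma}
\begin{proof}
Fix $|\theta|\le1/(3q\sqrt\lambda)$ and $y\in\C^w$, and put $y'=\bA_{j+1}\cdots\bA_qy$. Then
$$\big(\bH_{j-1}+\theta(\bH_j-\bH_{j-1})\big)y=\E_x\left[\overline\bA_1(x)\cdots\overline\bA_{j-1}(x)\,g(x)\right],$$
where $g(x)=\bA_jy'+\theta(\overline\bA_j(x)-\bA_j)y'$. For $v\in[w]$, let $f_v(\sigma)$ be the $v$-th coordinate of $\bA_j(\sigma)y'$. The $v$-th coordinate of $g$ is then $g_v=\E f_v+\theta(Sf_v-\E f_v)$. Every $\overline\bA_i(x)$ is a contraction, so Jensen's inequality and Lemma~\ref{lemma:magnify} give
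\begin{align*}
\norm[q]{\big(\bH_{j-1}+\theta(\bH_j-\bH_{j-1})\big)y}^q
&\le\E_x\norm[q]{g(x)}^q=\sum_v\norm[L_q]{g_v}^q\\
&\le\sum_v\norm[L_q]{f_v}^q=\E_\sigma\norm[q]{\bA_j(\sigma)y'}^q\le\norm[q]{y}^q.\qedhere
\end{align*}
\end{proof}

\begin{remark}
The last inequality uses that $\bA_j(\sigma)$ is a contraction for each $\sigma$, and the first uses the same for $\overline\bA_i(x)$. In a regular ROBP only the uniform averages need be contractions. This is why the proof needs permutation layers.
\end{remark}

\subsection{Final PRG construction}\label{sec:final-PRG}
Both our PRG and our WPRG come from the following theorem.

\begin{theorem}\label{thm:lq}
For all integers $n,q\ge2$ and every $\gamma\in(0,1]$, there is an explicit $G:\bits{d}\to\bits{n}$ with
$$d=O\left(q\log\left(\frac{q\log n}{\gamma}\right)\cdot\left(1+\frac{\log n}{\log q}\right)\right)$$
and the following property. For every permutation ROBP of length $n$, of any width, and all $0\le\ell<r\le n$, the matrix $\E_s[\bM_{\ell..r}(G(s)_{[\le r-\ell]})]$ is a $\gamma$-disc approximation of $\bM_{\ell..r}$ in $\ell_q$.
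\end{theorem}
\begin{proof}
Put $L=\lceil\log n/\log q\rceil$, $\delta=\gamma/(8qL)$ and $\lambda=(\delta/3q)^2$. Let $\Sigma_0=\{0,1\}$, and let $G_0$ be the identity map on $\Sigma_0$. For $t\in[L]$, take a $(q,\lambda)$-moment sampler $\Ext_t:\mathcal X_t\times\mathcal U_t\to\Sigma_{t-1}$ from Lemma~\ref{lemma:moment}. Set $\Sigma_t=\mathcal X_t\times\mathcal U_t^q$, and define $G_t:\Sigma_t\to\bits{q^t}$ by
$$G_t(x,u_1,\dots,u_q)=G_{t-1}(\Ext_t(x,u_1))\circ\cdots\circ G_{t-1}(\Ext_t(x,u_q)).$$
Let $G$ output the first $n$ bits of $G_L$.

Each level adds $O(q\log(q/\lambda))$ bits to the seed, which gives the bound on $d$. To compute an output bit, we read the base-$q$ digits of its position and apply $\Ext_L,\dots,\Ext_1$ in turn, keeping only the current seed. This takes space $O(d)$.

For correctness, append identity layers to $B_{\ell+1},\dots,B_r$. We may thus assume that the program has length $q^L$ and that we are approximating its full random walk matrix $\bM$. Fix $t\in[L]$ and cut the program into blocks of length $q^t$. Cut each block into $q$ sub-blocks of length $q^{t-1}$.

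For a given block, let $\bA_j(\sigma)$ be the transition matrix of its $j$-th sub-block on input $G_{t-1}(\sigma)$, and define $\bH_j$ by (\ref{eq:hybrid}) with the sampler $\Ext_t$. Then $\bH_0$ is the expected transition matrix of the block when its sub-blocks read independent outputs of $G_{t-1}$. Since $u_1,\dots,u_q$ are independent, $\bH_q$ is its expected transition matrix when it reads an output of $G_t$.

Let $\bN_{t,j}$ be the ordered product of the matrices $\bH_j$ over all blocks of length $q^t$. We have
$$\bN_{1,0}=\bM,\qquad\bN_{t,q}=\bN_{t+1,0}\quad(t<L),$$
and $\bN_{L,q}$ is the expected transition matrix of the program on the output of $G_L$. By Lemma~\ref{lemma:main}, in every block $\bH_j$ is a $\delta$-disc approximation of $\bH_{j-1}$. By Lemma~\ref{lemma:disc}(3), $\bN_{t,j}$ is a $4\delta$-disc approximation of $\bN_{t,j-1}$. There are $qL$ such steps. By Lemma~\ref{lemma:disc}(4), $\bN_{L,q}$ is an $8qL\delta$-disc approximation of $\bM$, and $8qL\delta=\gamma$.
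\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:PRG} and Corollary~\ref{cor:poly}]
Apply Theorem~\ref{thm:lq} with
$$q=2+\left\lfloor\sqrt{\log(a)/\nu}\right\rfloor,\qquad\gamma=\eps a^{-1/q}.$$
By Lemma~\ref{lemma:disc}(1) and (\ref{eq:accept}), the error is at most $a^{1/q}\gamma=\eps$. Since $\nu\ge1$,
$$q\log\left(\frac{q\log n}{\gamma}\right)\le\log a+q\nu+q\log q=O(\log a+\nu).$$
Also $q^2\ge2+\log(a)/\nu$, so $\log q\ge\frac12\log(2+\log(a)/\nu)$. This gives the stated seed length.

For the corollary, take $a=n^C$ for a constant $C\ge1$ with $w\le n^C$. Then $\log(a)/\nu=\Omega(\log^cn)$.
\end{proof}

\subsection{Programs with irreversible layers}
\begin{proof}[Proof of Theorem~\ref{thm:irreversible}]
Use the generator of Theorem~\ref{thm:PRG} with $a=w$ and error $\eps/(m+1)$, so that $\gamma=\eps w^{-1/q}/(m+1)$. Keep the notation from the proof of Theorem~\ref{thm:lq}. We compare $\bN_{t,j}$ with $\bN_{t,j-1}$ in the $\ell_\infty$ operator norm. Call a block \emph{bad} if it contains a layer that is not a permutation layer. There are at most $m$ bad blocks, and the other blocks form at most $m+1$ consecutive runs.

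On a run, Lemmas~\ref{lemma:main} and~\ref{lemma:disc} show that the product of the $\bH_j$ differs from the product of the $\bH_{j-1}$ by at most $4\delta$ in $\norm[q]{\cdot}$. The difference is therefore at most $4\delta w^{1/q}$ in $\norm[\infty]{\cdot}$.

In a bad block, the matrices $\bA_i(\sigma)$ are still stochastic. Let $\norm[\infty]{y}\le1$, and define $y'$ and $f_v$ as in the proof of Lemma~\ref{lemma:main}. Then $|f_v|\le1$, so
$$\norm[\infty]{(\bH_j-\bH_{j-1})y}\le\E_x\norm[\infty]{(\overline\bA_j(x)-\bA_j)y'}\le\Big(\sum_v\norm[L_q]{Sf_v-\E f_v}^q\Big)^{1/q}\le\lambda w^{1/q}\le\delta w^{1/q}.$$

All factors are stochastic, so these errors add, and $\norm[\infty]{\bN_{t,j}-\bN_{t,j-1}}\le8(m+1)\delta w^{1/q}$. Summing over the $qL$ steps bounds the total error by $(m+1)\gamma w^{1/q}=\eps$.
\end{proof}

\section{Lower Bound for Unbounded Width}\label{sec:lower}
As in~\cite{HPV21}, we show that the entropy of the output must grow at every scale. The distinguisher stores one part of its input and uses the next part to erase what it stored. With $a$ accept states, it can afford to leave $\log a$ bits unerased.

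\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $X$ be the output of the generator on a uniform seed. For an interval $I\subseteq[n]$, let $X_I$ be the corresponding substring, and write $H$ for Shannon entropy. Put
$$h=\tfrac18\log\tfrac1{8\eps},\qquad t=h+\tfrac14\log a,\qquad k=1+\lceil t/h\rceil,\qquad b=\lceil\log(1/\eps)\rceil.$$

\emph{Claim.} If an interval $I$ is cut into consecutive intervals $I_1,\dots,I_k$, each of length at least $b$, then $H(X_{I_j})\le H(X_I)-t$ for some $j$.

Suppose not. Then $H(X_I\mid X_{I_1})<t$. By the chain rule, there is some $j\ge2$ for which $Y=X_{I_1\cup\dots\cup I_{j-1}}$ and $Z=X_{I_j}$ satisfy $H(Z\mid Y)\le t/(k-1)\le h$. We also have $H(Y\mid Z)\le H(X_I)-H(Z)<t$. Call a pair $(y,z)$ in the support \emph{typical} if
$$\Pr[Z=z\mid Y=y]\ge2^{-4h}\qquad\text{and}\qquad\Pr[Y=y\mid Z=z]\ge2^{-4t}.$$
By Markov's inequality, $(Y,Z)$ is typical with probability at least $1/2$.

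Let $\mathcal Y$ be the set of strings $y$ that occur in a typical pair. For each such $y$, choose $\beta(y)$ so that $(y,\beta(y))$ is typical. Then $\Pr[Y\in\mathcal Y,\ Z=\beta(Y)]\ge2^{-4h-1}$, and every $z$ has at most $2^{4t}=a2^{4h}$ preimages under $\beta$. For each $z$, keep the $a$ preimages with the largest $\Pr[Y=y,Z=z]$, or all of them if there are fewer. The set $\mathcal Y'$ of kept strings satisfies
$$\Pr[Y\in\mathcal Y',\ Z=\beta(Y)]\ge2^{-8h-1}=4\eps.$$
Choose $\iota:\mathcal Y'\to[a]$ so that $y\mapsto(\beta(y),\iota(y))$ is injective.

Consider the following permutation ROBP on the state set $\bits{|Y|}\times\bits{|Z|}\times[a]$. It starts at $(0,0,1)$ and ignores all bits outside $I_1\cup\dots\cup I_j$.
\begin{enumerate}
\item It XORs the bits in $I_1\cup\dots\cup I_{j-1}$ into the first register.
\item Along with the last of these steps, it applies a fixed permutation of the states that sends $(y,0,1)$ to $(0,\beta(y),\iota(y))$ for every $y\in\mathcal Y'$.
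\item It XORs the bits in $I_j$ into the second register.
\end{enumerate}
The accept states are the $a$ states of the form $(0,0,i)$. This program accepts $X$ with probability at least $4\eps$. For each $y$ it accepts at most one $z$, so it accepts a uniform input with probability at most $2^{-b}\le\eps$. This contradicts the PRG property and proves the claim.

Let $D=\lfloor\log(n/b)/\log k\rfloor$. Start from an interval of length $bk^D\le n$ and apply the claim $D$ times, each time with equal parts. This gives $H(X)\ge tD$, and the seed length is at least $H(X)$.

Since $\eps\le1/16$, we have $h\ge\frac1{32}\log(1/\eps)$. Hence $t=\Omega(\log(a/\eps))$ and $k\le3+8\log(a)/\log(1/\eps)$. It follows that $bk\le10\log(a/\eps)\le\sqrt n$, so $D=\Omega(\log n/\log k)$.
\end{proof}

\section{WPRG for Permutation ROBPs}\label{sec:WPRG}
Pad $n$ to a power of $2$. Call $(\ell,r)$ \emph{dyadic} if $0\le\ell<r\le n$ and $r-\ell$ is a power of $2$ that divides $\ell$. Suppose that a base approximation $\bM^{(0)}_{\ell..r}$ is given for every dyadic pair with $r-\ell>1$. The recursion of~\cite{CL20,CL24} sets $\bM^{(k)}_{r-1..r}=\bM_{r-1..r}$ for all $k\ge0$. For $k\ge1$, $r-\ell>1$ and $m=(\ell+r)/2$, it sets
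\begin{equation}\label{eq:recursion}
\bM^{(k)}_{\ell..r}=\sum_{i+j=k}\bM^{(i)}_{\ell..m}\bM^{(j)}_{m..r}-\sum_{i+j=k-1}\bM^{(i)}_{\ell..m}\bM^{(j)}_{m..r}.
\end{equation}
In~\cite{CL24} this recursion is analyzed for singular value approximation. The next lemma gives an analysis that works in every operator norm.

\begin{lemma}[main]\label{lemma:reduction}
Fix an operator norm in which every $\bM_{r-1..r}$ is a contraction. Suppose that $\bM^{(0)}_{\ell..r}$ is a $\gamma$-disc approximation of $\bM_{\ell..r}$ for every dyadic $(\ell,r)$, and that $R:=1/(10\gamma(1+\log n))\ge3$. Then for every $k\ge0$,
$$\norm{\bM^{(k)}_{0..n}-\bM_{0..n}}\le(R-1)^{-k}.$$
\end{lemma}
\begin{proof}
Define the formal power series $\bP_{\ell..r}(z)=(1-z)\sum_{k\ge0}\bM^{(k)}_{\ell..r}z^k$. Then $\bP_{r-1..r}(z)=\bM_{r-1..r}$. For $r-\ell>1$, comparing coefficients in (\ref{eq:recursion}) gives
\begin{equation}\label{eq:poly}
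\bP_{\ell..r}(z)=\bP_{\ell..m}(z)\bP_{m..r}(z)+(1-z)\bE_{\ell..r},\qquad\bE_{\ell..r}:=\bM^{(0)}_{\ell..r}-\bM^{(0)}_{\ell..m}\bM^{(0)}_{m..r}.
\end{equation}
By induction, $\bP_{\ell..r}$ is a polynomial and $\bP_{\ell..r}(1)=\bM_{\ell..r}$. By parts 2 and 3 of Lemma~\ref{lemma:disc}, $\bE_{\ell..r}$ is $5\gamma$-small at $\bM_{\ell..r}$.

We prove by induction on $t=\log(r-\ell)$ that $\bP_{\ell..r}(z)$ is a contraction whenever
$$|z-1|\le R_t:=\frac1{10\gamma(t+1)}.$$
The case $t=0$ is clear. For $t\ge1$, the polynomial $\bF=\bP_{\ell..m}\bP_{m..r}$ is a contraction on the circle $|z-1|=R_{t-1}$, and its mean on that circle is $\bF(1)=\bM_{\ell..r}$. Let $|z-1|\le R_t$. Then $\bF(z)$ is the average of $\bF$ over the circle against the Poisson kernel, and this kernel is at least
$$\frac{1-R_t/R_{t-1}}{1+R_t/R_{t-1}}=\frac1{2t+1}\ge\beta:=\frac1{2(t+1)}.$$
Hence $\bF(z)=\beta\bM_{\ell..r}+(1-\beta)\bC$ for some contraction $\bC$. By (\ref{eq:poly}),
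$$\bP_{\ell..r}(z)=\beta\left(\bM_{\ell..r}+\frac{1-z}{\beta}\bE_{\ell..r}\right)+(1-\beta)\bC.$$
Since $|1-z|/\beta\le1/(5\gamma)$, this is an average of contractions, which completes the induction.

In particular, $\bP_{0..n}(z)$ is a contraction for $|z|\le R-1$. By Cauchy's estimate, its $j$-th coefficient has norm at most $(R-1)^{-j}$. The coefficients of degree at most $k$ sum to $\bM^{(k)}_{0..n}$, and all the coefficients sum to $\bM_{0..n}$. The difference has norm at most $\sum_{j>k}(R-1)^{-j}\le(R-1)^{-k}$.
\end{proof}

\subsection{Final WPRG construction}
To turn $\bM^{(k)}_{0..n}$ into a WPRG, we expand it into products and then derandomize each product. The expansion is from~\cite{CL24}. Appendix~\ref{app:expand} verifies the form that we use.

\begin{lemma}\label{lemma:expand}
Let $k\ge1$. To each $\tau\in\bits{2k\log n}$ one can assign, in space $O(k\log n)$, a sign $\sigma_\tau\in\{-1,0,1\}$ and a partition $\Pi_\tau$ of $(0,n]$ into at most $k\log n+1$ dyadic intervals, so that
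$$\bM^{(k)}_{0..n}=\sum_\tau\sigma_\tau\prod_{(\ell,r]\in\Pi_\tau}\bM^{(0)}_{\ell..r}.$$
Each product is taken from left to right.
\end{lemma}

\begin{lemma}[\cite{CW26}]\label{lemma:CW}
For all $h$, $s$ and $\eta\in(0,1)$, there is an explicit $\eta$-WPRG for permutation ROBPs of length $h$ over the alphabet $\bits{s}$, of any width, with one accept state. Its seed length is
$$O\left(s+\log h\cdot\left(\log\log h+\sqrt{\log(1/\eta)}\right)+\log(1/\eta)\right).$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:WPRG}]
Write $\Lambda=\log a$ and $c'=\min\{c,1/8\}$. Choose
$$q=\lceil\Lambda^{c'}\rceil,\qquad b=\left\lceil\frac{\sqrt{\Lambda\log\Lambda}}{q}\right\rceil,\qquad k=\left\lceil\frac{\Lambda/q+\log(2/\eps)}{b}\right\rceil,\qquad\gamma=\frac1{10(2^b+1)(1+\log n)}.$$
Let $G:\bits{d_0}\to\bits{n}$ be the generator of Theorem~\ref{thm:lq} for these $q$ and $\gamma$. For a length $j$, define $G^{j}(s)=G(s)_{[\le j]}$ if $j>1$, and let $G^1(s)$ be the first bit of $s$. Use the base approximations
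$$\bM^{(0)}_{\ell..r}=\E_s\left[\bM_{\ell..r}(G^{r-\ell}(s))\right],$$
which are exact when $r-\ell=1$. Lemma~\ref{lemma:reduction} applies in $\ell_q$ with $R-1=2^b$. By (\ref{eq:accept}),
\begin{equation}\label{eq:wprg-error}
\left|\vst^\top\bM^{(k)}_{0..n}\ved-\E_x[B(x)]\right|\le2^{\Lambda/q-bk}\le\eps/2.
\end{equation}

Put $h=k\log n+1$. For $\tau\in\bits{2k\log n}$ and $s_1,\dots,s_h\in\bits{d_0}$, define $x_\tau(s_1,\dots,s_h)\in\bits{n}$ by filling the $i$-th interval $(\ell,r]$ of $\Pi_\tau$ with $G^{r-\ell}(s_i)$. Any remaining $s_i$ are ignored. For fixed $\tau$, the function $B\circ x_\tau$ is a permutation ROBP of length $h$ over $\bits{d_0}$ with at most $a$ accept states. By Lemma~\ref{lemma:expand},
$$\vst^\top\bM^{(k)}_{0..n}\ved=\sum_\tau\sigma_\tau\E[B\circ x_\tau].$$

Let $(G',\rho')$ be the WPRG of Lemma~\ref{lemma:CW} for length $h$, alphabet $\bits{d_0}$ and error $\eta=\eps/(2an^{2k})$. Summing over accept states shows that it estimates each $\E[B\circ x_\tau]$ within $a\eta$. On the seed $(\tau,s')$, our WPRG outputs the string $x_\tau(G'(s'))$ with weight $n^{2k}\sigma_\tau\rho'(s')$. Its estimate is within $n^{2k}a\eta=\eps/2$ of $\vst^\top\bM^{(k)}_{0..n}\ved$. By (\ref{eq:wprg-error}), its total error is at most $\eps$.

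It remains to bound the seed length. Since $q\le2\Lambda^{1/8}$, we have $b\ge\Lambda^{3/8}/2$ and $qb=\Theta(\sqrt{\Lambda\log\Lambda})$. The assumption on $a$ gives $\log q+\log\log n=O(b)$. Hence
$$d_0=O\left(qb\left(1+\frac{\log n}{\log q}\right)\right)=O\left(\Lambda+\log n\cdot\sqrt{\Lambda/\log\Lambda}\right).$$
The assumption on $\eps$ gives $\log(1/\eps)\le2\Lambda/q$, so $k=O(\sqrt{\Lambda/\log\Lambda})$. Finally, $\log(1/\eta)\ge h$, so the seed length of $G'$ is $O(d_0+\log(1/\eta))$. The total is $O(d_0+k\log n+\Lambda)$, as claimed. Every component is computable within this much space.
\end{proof}

\begin{thebibliography}{AKMPSV20}
\bibitem[Agr19]{Agr19} R. Agrawal. Samplers and extractors for unbounded functions. RANDOM 2019.
\bibitem[AKMPSV20]{AKMPSV20} A. Ahmadinejad, J. Kelner, J. Murtagh, J. Peebles, A. Sidford, S. Vadhan. High-precision estimation of random walks in small space. FOCS 2020.
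\bibitem[APPSV23]{APPSV23} A. Ahmadinejad, J. Peebles, E. Pyne, A. Sidford, S. Vadhan. Singular value approximation and sparsifying random walks on directed graphs. FOCS 2023.
\bibitem[Arm98]{Arm98} R. Armoni. On the derandomization of space-bounded computations. RANDOM 1998.
\bibitem[BCG20]{BCG20} M. Braverman, G. Cohen, S. Garg. Pseudorandom pseudo-distributions with near-optimal error for read-once branching programs. SIAM J. Comput., 2020.
\bibitem[BRRY14]{BRRY14} M. Braverman, A. Rao, R. Raz, A. Yehudayoff. Pseudorandom generators for regular branching programs. SIAM J. Comput., 2014.
\bibitem[CDG26]{CDG26} G. Cohen, D. Doron, N. Goldgraber. A forward--backward weight analysis of INW for permutation branching programs. arXiv:2607.18168, 2026.
\bibitem[CHLTW23]{CHLTW23} L. Chen, W. Hoza, X. Lyu, A. Tal, H. Wu. Weighted pseudorandom generators via inverse analysis of random walks and shortcutting. FOCS 2023.
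\bibitem[CL20]{CL20} E. Chattopadhyay, J.-J. Liao. Optimal error pseudodistributions for read-once branching programs. CCC 2020. arXiv:2002.07208.
\bibitem[CL24]{CL24} E. Chattopadhyay, J.-J. Liao. Recursive error reduction for regular branching programs. ITCS 2024.
\bibitem[CW26]{CW26} K. Cheng, R. Wu. Weighted pseudorandom generators for read-once branching programs via weighted pseudorandom reductions. SODA 2026. arXiv:2502.08272.
\bibitem[De11]{De11} A. De. Pseudorandomness for permutation and regular branching programs. CCC 2011.
\bibitem[GG81]{GG81} O. Gabber, Z. Galil. Explicit constructions of linear-sized superconcentrators. J. Comput. Syst. Sci., 1981.
\bibitem[GUV09]{GUV09} V. Guruswami, C. Umans, S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. J. ACM, 2009.
\bibitem[HPV21]{HPV21} W. Hoza, E. Pyne, S. Vadhan. Pseudorandom generators for unbounded-width permutation branching programs. ITCS 2021.
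\bibitem[HPV24]{HPV24} W. Hoza, E. Pyne, S. Vadhan. Limitations of the Impagliazzo--Nisan--Wigderson pseudorandom generator against permutation branching programs. Algorithmica, 2024.
\bibitem[INW94]{INW94} R. Impagliazzo, N. Nisan, A. Wigderson. Pseudorandomness for network algorithms. STOC 1994.
\bibitem[KNP11]{KNP11} M. Kouck\'y, P. Nimbhorkar, P. Pudl\'ak. Pseudorandom generators for group products. STOC 2011.
\bibitem[LPV23]{LPV23} C. H. Lee, E. Pyne, S. Vadhan. On the power of regular and permutation branching programs. RANDOM 2023.
\bibitem[Nis92]{Nis92} N. Nisan. Pseudorandom generators for space-bounded computation. Combinatorica, 1992.
\bibitem[NZ96]{NZ96} N. Nisan, D. Zuckerman. Randomness is linear in space. J. Comput. Syst. Sci., 1996.
\bibitem[Ope26]{Ope26} OpenAI. Exact derandomization of logarithmic space: L = RL = BPL. Preprint, September 2026.
\bibitem[PV21]{PV21} E. Pyne, S. Vadhan. Pseudodistributions that beat all pseudorandom generators. CCC 2021.
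\bibitem[RTV06]{RTV06} O. Reingold, L. Trevisan, S. Vadhan. Pseudorandom walks on regular digraphs and the RL vs.\ L problem. STOC 2006.
\bibitem[RV05]{RV05} E. Rozenman, S. Vadhan. Derandomized squaring of graphs. RANDOM 2005.
\bibitem[RVW00]{RVW00} O. Reingold, S. Vadhan, A. Wigderson. Entropy waves, the zig-zag graph product, and new constant-degree expanders and extractors. FOCS 2000.
\bibitem[Ste12]{Ste12} T. Steinke. Pseudorandomness for permutation branching programs without the group theory. ECCC, 2012.
\end{thebibliography}

\appendix
\section{Proof of Lemma~\ref{lemma:phi}}\label{app:phi}
\begin{proof}
By Bernoulli's inequality,
$$|1+z|^q=(1+2\Real z+|z|^2)^{q/2}\ge1+q\Real z+\tfrac q2|z|^2,$$
so $\phi(z)\ge|z|^2$. Clarkson's inequality for the numbers $1+z$ and $1$ states that
$$|1+z/2|^q+|z/2|^q\le\tfrac12\left(|1+z|^q+1\right).$$
This is the same as $\phi(z)\ge2\phi(z/2)+2|z/2|^q$, so $\phi(z)\ge2|z/2|^q$. Averaging the two lower bounds gives the first inequality.

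View $|\cdot|^q$ as a function on $\mathbb R^2$. Its Hessian at a point $p$ has norm $q(q-1)|p|^{q-2}$. Taylor's theorem therefore gives
$$\phi(z)\le\tfrac12q^2|z|^2(1+|z|)^{q-2}.$$
If $|z|\le1/q$, then $(1+|z|)^{q-2}\le e$, and $\phi(z)\le2q^2|z|^2$. Otherwise $1+|z|\le2q|z|$, and $\phi(z)\le(2q|z|)^q$.
\end{proof}

\section{Proof of Lemma~\ref{lemma:expand}}\label{app:expand}
\begin{proof}
Expand (\ref{eq:recursion}) depth first, starting from $\bM^{(k)}_{0..n}$. Stop at every matrix of order $0$ or of length $1$. At a matrix of order $j\ge1$ and length greater than $1$, use the next $2j$ bits of $\tau$ to select one of its $2j+1\le4^j$ terms. The orders at any fixed depth sum to at most $k$. Hence at most $2k\log n$ bits are read and at most $k\log n$ intervals are split, which leaves at most $k\log n+1$ intervals.

If every selection is valid and all unread bits are zero, let $\sigma_\tau$ be the product of the selected signs, and let $\Pi_\tau$ be the resulting partition. Otherwise let $\sigma_\tau=0$ and $\Pi_\tau=\{(0,n]\}$. Each term of the full expansion then arises from exactly one $\tau$. The recursion has depth $\log n$ and stores $O(\log(2k))$ bits per level, in addition to $\tau$ and the current interval. This is $O(k\log n)$ space.
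\end{proof}

\end{document}
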